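\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ii}{\mathrm{i}}
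\DeclareMathOperator{\tr}{tr}

\title[Lorentzian chains and symmetric random circuits]{Lorentzian chains, braid groups and symmetric random circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that local random quantum circuits with a continuous symmetry converge in polynomial time in every moment. For charge-conserving circuits on $n$ qubits, the spectral gap of the $t$th moment is at least $cn^{-8}$, independently of $t$. For $\SU(d)$-symmetric circuits of two-site gates it is at least $c_\eta n^{-18}t^{-\eta}$, for every $\eta>0$.

Both bounds come from one inequality. In every unitary representation of the annular braid group, a natural chain of $n-1$ subgroups has spectral gap at least $1-\cos(\pi/n)$, which is the value for the symmetric group. We prove this by carrying the local-to-global principle for hereditary Lorentzian polynomials over to forms with coefficients in a Hilbert space. As a further application, we show that every Hurwitz orbit of a finite group mixes in polynomial time.
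\end{abstract}

\maketitle
\thispagestyle{empty}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Random quantum circuits are a standard model of chaotic dynamics and a standard source of pseudorandom unitaries. Brand\~ao, Harrow and Horodecki \cite{BHH} proved that a circuit of random local gates on $n$ sites matches the first $t$ moments of the Haar measure after a number of steps polynomial in $n$ and $t$. The rate is governed by a spectral gap, and Chen, Haah, Haferkamp, Liu, Metger and Tan \cite{CHHLMT} gave an inverse polynomial bound for this gap which does not depend on $t$.

Much less is known when the gates respect a continuous symmetry. The limiting distribution is well understood \cite{Mar,MLH,MSSY}, but the rate is not. For a conserved charge, Hearth, Flynn, Chandran and Laumann \cite{HFCL} conjectured that the gap is set by diffusion, so that on a line it is of order $n^{-2}$ whatever the moment. For $\SU(d)$ symmetry, Li, Zheng, Liu and Jiang \cite{LZLJ} explained why the usual finite-size criteria fail, and left the convergence time open. Li, Zheng and Liu \cite{LZL} later constructed symmetric circuits whose second moments converge in polynomial time. We know of no earlier polynomial bound for any $t\geq 3$, for either symmetry.

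In this paper we prove polynomial convergence for all $t$, for the nearest-neighbour circuits of both kinds. The method comes from the theory of Lorentzian polynomials on cones. Br\"and\'en and Leake \cite{BL} showed that the Lorentzian property of a hereditary polynomial can be checked on faces of codimension two, where it says that a quadratic form has at most one positive eigenvalue. A Bochner inequality and the Perron--Frobenius theorem then carry this information to the whole complex. We apply the same scheme to the fan of the permutohedron, but we let the variables take values in a flat bundle of Hilbert spaces. The quadratic condition survives, and it does so for \emph{every} flat bundle. This is why our bounds can be uniform in $t$: all moments of a circuit are representations of a single braid group.

Our exponents are not the conjectured ones. For a conserved charge we prove a $t$-independent polynomial bound, as \cite{HFCL} predicts, but not the order $n^{-2}$. For $\SU(d)$ symmetry we lose a factor $t^\eta$, and we only treat two-site gates.
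\\[1ex]

\noindent
{\bf Outline.} In Section \ref{chains} we define Lorentzian chains of subspaces, bound their spectral gap, and prove a Hodge index inequality with coefficients in a flat bundle. In Section \ref{braids} we show that every unitary representation of the annular braid group gives a Lorentzian chain, Theorem \ref{main-braid}. In Section \ref{tableaux} we apply this to the representations given by standard tableaux, which yields a gap for a family of nonlocal gate groups.

In Section \ref{circuits} we write these nonlocal gates as short products of local ones, and deduce the gap for charge-conserving circuits, Theorem \ref{main-U1}, and for $\SU(d)$-symmetric circuits, Theorem \ref{main-SUd}. In Section \ref{hurwitz} we bound the mixing time of Hurwitz moves, Theorem \ref{main-hurwitz}.
\\[1ex]

\noindent
{\bf Related work.} Leake, Lindberg and Oveis Gharan \cite{LLO} were the first to derive spectral gaps for path complexes from \cite{BL}. They identified $1/2$ as the critical value for links of codimension two, and the same threshold appears here. Theorem \ref{gap} is a case of the angle criterion of Dymara and Januszkiewicz \cite{DJ} and Kassabov \cite{Kas}. Hodge theory with unitary coefficients is classical, see \cite{Tim}, and Lemma \ref{index} is proved by a standard $L^2$ argument. What is new is that these two tools fit together on the braid group, and that the result controls random circuits.

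Jucys--Murphy elements and Young's orthogonal form were brought to symmetric circuits in \cite{LZLJ,LZL}. Comparing gaps through short words is a standard device for Kazhdan constants, and it was applied to circuits in \cite{CHHLMT}.

\section{Lorentzian chains}\label{chains}

The two-dimensional faces of the permutohedron are squares and hexagons. The volume polynomial of the hexagonal fan is
$$
\sum_{k\in\ZZ/6\ZZ}\left(t_kt_{k+1}-\tfrac12t_k^2\right).
$$
Its Hessian has exactly one positive eigenvalue, which belongs to the constant vector. If we substitute two vectors $v$ and $w$ alternately for the variables, we get $\frac32(4\langle v,w\rangle-|v|^2-|w|^2)$. This suggests the following analogue of the quadratic condition in \cite[Section 3]{BL}. In this section and the next, a complex Hilbert space is regarded as a real one, with the real part of its inner product.

\begin{definition}
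Let $M_1,\ldots,M_{n-1}$ be closed subspaces of a Hilbert space, with orthogonal projections $P_1,\ldots,P_{n-1}$. They form a \emph{Lorentzian chain} if
\begin{itemize}
\item[(S)] $P_j$ and $P_k$ commute whenever $|j-k|\geq2$, and
\item[(Q)] $4\langle v,w\rangle-|v|^2-|w|^2\leq0$ whenever $v\in M_j$ and $w\in M_{j+1}$ are orthogonal to $M_j\cap M_{j+1}$.
\end{itemize}
\end{definition}

By rescaling $v$ and $w$, the inequality in (Q) is equivalent to $\langle v,w\rangle\leq|v||w|/2$. As in \cite[Section 2]{BL}, the passage from local to global goes through an inequality of the form $H^2\succeq\gamma H$.

\begin{theorem}\label{gap}
Suppose $M_1,\ldots,M_{n-1}$ form a Lorentzian chain, and let $P$ be the projection onto their intersection. Then
$$
\sum_{j=1}^{n-1}(I-P_j)\succeq\left(1-\cos\frac\pi n\right)(I-P).
$$
\end{theorem}

\begin{proof}
Fix a vector $x$ and let $a_j=x-P_jx$. We claim that
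\begin{equation}\label{adjacent}
\langle a_j,a_{j+1}\rangle\geq-\tfrac12|a_j||a_{j+1}|.
\end{equation}
We may assume that $x$ is a unit vector orthogonal to $M_j\cap M_{j+1}$. Let $v=P_jx$ and $w=P_{j+1}x$. If one of $v,w,a_j,a_{j+1}$ vanishes, then the left side of \eqref{adjacent} is nonnegative. Otherwise there are $\alpha,\beta\in(0,\pi/2)$ and unit vectors $e,f$ orthogonal to $x$ with
\begin{align*}
v/|v|&=x\cos\alpha+e\sin\alpha, & a_j/|a_j|&=x\sin\alpha-e\cos\alpha,\\
w/|w|&=x\cos\beta+f\sin\beta, & a_{j+1}/|a_{j+1}|&=x\sin\beta-f\cos\beta.
\end{align*}
Hence
$$
\frac{\langle v,w\rangle}{|v||w|}+\frac{\langle a_j,a_{j+1}\rangle}{|a_j||a_{j+1}|}=\cos(\alpha-\beta)\,(1+\langle e,f\rangle)\geq0,
$$
and \eqref{adjacent} follows from (Q).

By (S) we have $\langle a_j,a_k\rangle\geq0$ for $|j-k|\geq2$. Thus $H=\sum_j(I-P_j)$ satisfies
$$
|Hx|^2\geq\sum_{j=1}^{n-1}|a_j|^2-\sum_{j=1}^{n-2}|a_j||a_{j+1}|\geq\left(1-\cos\frac\pi n\right)\sum_{j=1}^{n-1}|a_j|^2,
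$$
because the path on $n-1$ vertices has Perron--Frobenius eigenvalue $2\cos(\pi/n)$. The last sum equals $\langle Hx,x\rangle$. So $H$ has no spectrum in the interval $(0,1-\cos(\pi/n))$, and its kernel is the range of $P$.
\end{proof}

We shall verify (Q) with the next lemma. A \emph{flat bundle} is a bundle of separable real Hilbert spaces with locally constant orthogonal transition maps. For forms $\alpha,\beta$ with values in such a bundle, $\langle\alpha\wedge\beta\rangle$ denotes the wedge product combined with the inner product.

\begin{lemma}\label{index}
Let $(U,\omega)$ be a complete K\"ahler surface on which a finite group $W$ acts by holomorphic isometries. Let $E$ be a $W$-equivariant flat bundle with no nonzero $W$-invariant parallel section. If $\alpha$ is a smooth, closed, square-integrable and $W$-invariant real $(1,1)$-form with values in $E$, then
$$
\int_U\langle\alpha\wedge\alpha\rangle\leq0.
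$$
\end{lemma}

\begin{proof}
If a scalar real $(1,1)$-form $\beta$ has eigenvalues $b_1,b_2$ with respect to $\omega$, then $\beta\wedge\beta=b_1b_2\,\omega^2\leq\frac14(\tr\beta)^2\omega^2$, where $\tr\beta=b_1+b_2$. Summing over a local parallel orthonormal frame, we get
$$
\langle\beta\wedge\beta\rangle\leq\tfrac14|\tr\beta|^2\omega^2
$$
for forms with values in $E$. Let $\varphi$ be a smooth $W$-invariant section with compact support, and let $\beta=\alpha-\ii\partial\bar\partial\varphi$. Since $\omega$ is K\"ahler, $\Delta\varphi:=\tr(\ii\partial\bar\partial\varphi)$ is the Laplacian of $\varphi$ up to a positive constant. By Stokes' theorem,
$$
\int_U\langle\alpha\wedge\alpha\rangle=\int_U\langle\beta\wedge\beta\rangle\leq\frac14\int_U|\tr\alpha-\Delta\varphi|^2\omega^2 .
$$
It therefore suffices to show that the sections $\Delta\varphi$ are dense among the $W$-invariant $L^2$ sections.

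Let $h$ be an invariant $L^2$ section orthogonal to all of them. Averaging test sections over $W$ shows that $h$ is weakly harmonic. It is then smooth, by the interior estimates for its components in a parallel frame. Integration by parts gives
$$
\int_U\zeta^2|\nabla h|^2\omega^2\leq4\int_U|\nabla\zeta|^2|h|^2\omega^2
$$
for every Lipschitz function $\zeta$ with compact support. By completeness we may let $\zeta$ increase to $1$ while $\sup|\nabla\zeta|\to0$. Hence $h$ is parallel, and so $h=0$.
\end{proof}

\section{Annular braid groups}\label{braids}

The \emph{annular braid group} $\BB_n$ is generated by $\sigma_1,\ldots,\sigma_{n-1}$, which satisfy the braid relations, and by commuting elements $Y_1,\ldots,Y_n$ with
$$
\sigma_jY_j\sigma_j=Y_{j+1},\qquad \sigma_jY_k=Y_k\sigma_j\quad\mbox{for }k\neq j,j+1.
$$
It is the Artin group of type $B_n$, and hence the fundamental group of the space of $n$-element subsets of $\CC^*$, see \cite{Bri}. With base point $\{1,\ldots,n\}$, the element $\sigma_j$ exchanges $j$ and $j+1$ by a counterclockwise half turn, and $Y_j$ moves $j$ once counterclockwise around the circle $|z|=j$. The product $Y_1\cdots Y_n$ is central, and is represented by a full rotation of the configuration. Let
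$$
G_j=\langle Y_1,\ldots,Y_n,\sigma_j\rangle,\qquad1\leq j\leq n-1.
$$
We write $\HH^G$ for the space of vectors in $\HH$ fixed by a group $G$.

\begin{proposition}\label{hexagon}
Let $\HH$ be a unitary representation of $\BB_3$. If $v\in\HH^{G_1}$ and $w\in\HH^{G_2}$ are orthogonal to $\HH^{\BB_3}$, then $4\langle v,w\rangle\leq|v|^2+|w|^2$.
\end{proposition}

\begin{proof}
Replace $\HH$ by the subrepresentation generated by $v$ and $w$. Then $\HH$ is separable, it has no nonzero invariant vector, and $Z=Y_1Y_2Y_3$ acts trivially.

\emph{The bundle.} The representation defines a flat bundle on the space $C$ of three-element subsets of $\CC^*$. Let $r_1\leq r_2\leq r_3$ be the moduli of the three points, and set $C_1=\{r_2<r_3\}$ and $C_2=\{r_1<r_2\}$. Dividing by the outermost point identifies $C_1$ with the product of $\CC^*$ and the space of two-element subsets of the punctured unit disc. So the image of $\pi_1(C_1)$ in $\BB_3$ is $\langle Z,Y_1,\sigma_1\rangle=G_1$. Dividing by the innermost point shows that the image of $\pi_1(C_2)$ is $\langle Z,Y_2,\sigma_2\rangle=G_2$. Thus $v$ and $w$ extend to parallel sections over $C_1$ and $C_2$. The set $C_1\cap C_2$ is connected and contains the base point, so on it the two sections have the constant inner product $\langle v,w\rangle$.

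Pull the bundle back to ordered triples. Since $Z$ acts trivially, it descends to an $\Sym_3$-equivariant flat bundle $E$ on the surface
$$
U=\{(z_1:z_2:z_3)\ :\ z_1,z_2,z_3\mbox{ are distinct and nonzero}\}.
$$
An invariant parallel section of $E$ is the same as a vector in $\HH^{\BB_3}$, so there is none except zero. Let $N_a\subset U$ be the set where $|z_a|$ is strictly smaller than the other two moduli, and let $N_a'$ be the set where it is strictly larger. Then $w$ gives a parallel section on each $N_a$, and $v$ gives one on each $N_a'$.

\emph{The metric.} Let $\Sigma=\PP^1\setminus\{0,1,\infty\}$. The ratios $(z_1/z_2,z_2/z_3,z_3/z_1)$ identify $U$ with the closed submanifold $\{u_1u_2u_3=1\}$ of $\Sigma^3$. Let $\omega$ be the restriction of the product of the hyperbolic metrics. It is complete, K\"ahler and $\Sym_3$-invariant. Its volume is finite, since $\Sigma$ has finite area and any two of the three coordinates embed $U$ in $\Sigma^2$.

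The closure $X$ of $U$ in $(\PP^1)^3$ is the smooth toric surface of the hexagonal fan. The hyperbolic metric on $\Sigma$ dominates a multiple of the round metric. Hence every smooth form on $X$ is bounded with respect to $\omega$, and so is square-integrable on $U$.

\emph{The form.} For $\{a,b,c\}=\{1,2,3\}$, let $D_a\subset X$ be the curve $z_a/z_b=z_a/z_c=0$, and let $D_a'$ be the curve $z_b/z_a=z_c/z_a=0$. These are the six toric curves of $X$. Each has self-intersection $-1$, and $D_a\cdot D_b'=1$ for $a\neq b$. Choose a smooth function $\chi$ on $(0,\infty)$ with $\chi(s)=\log s$ for $s\leq1/4$ and $\chi(s)=0$ for $s\geq1/2$, and let
$$
s_a=|z_a/z_b|^2+|z_a/z_c|^2,\qquad\eta_a=-\frac{\ii}{2\pi}\partial\bar\partial\,\chi(s_a).
$$
In the chart with coordinates $z_a/z_b$ and $z_b/z_c$, the first coordinate is an equation for $D_a$, and $s_a=|z_a/z_b|^2(1+|z_b/z_c|^2)$. The same holds with $b$ and $c$ exchanged, and these two charts cover $D_a$. So $e^{\chi(s_a)}$ is the squared norm of the canonical section of $\mathcal O(D_a)$ for a smooth Hermitian metric. Thus $\eta_a$ extends to a smooth closed form on $X$ which represents $D_a$. Its support in $U$ lies in $N_a$. Replacing each $z_k$ by $1/z_k$ gives a form $\eta_a'$ which represents $D_a'$ and whose support in $U$ lies in $N_a'$.

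The form
$$
\alpha=\sum_{a=1}^3\left(\eta_a'\otimes v+\eta_a\otimes w\right)
$$
satisfies the hypotheses of Lemma \ref{index}. Two distinct sets among the $N_a$ and $N'_a$ meet only if they are $N_a$ and $N_b'$ with $a\neq b$. Therefore
$$
0\geq\int_U\langle\alpha\wedge\alpha\rangle=-3|v|^2-3|w|^2+12\langle v,w\rangle.\qedhere
$$
\end{proof}

The next theorem is the main theorem of this section.

\begin{theorem}\label{main-braid}
Let $\HH$ be any unitary representation of $\BB_n$, where $n\geq2$. Then $\HH^{G_1},\ldots,\HH^{G_{n-1}}$ form a Lorentzian chain. Consequently, if $P_j$ and $P$ are the projections onto $\HH^{G_j}$ and $\HH^{\BB_n}$, then
$$
\sum_{j=1}^{n-1}(I-P_j)\succeq\left(1-\cos\frac\pi n\right)(I-P)\succeq\frac2{n^2}(I-P).
$$
\end{theorem}

\begin{proof}
Let $F_j=\langle Y_j,\sigma_j\rangle$, which contains $Y_{j+1}$. If two groups commute, then so do the projections onto their fixed spaces. Hence $P_j$ is the product of the commuting projections which belong to $F_j$ and to the groups $\langle Y_k\rangle$, $k\neq j,j+1$. For $|j-k|\geq2$ the groups $F_j$ and $F_k$ commute. It follows that $P_jP_k$ is the projection onto $\HH^{G_j}\cap\HH^{G_k}$, which proves (S).

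The elements $Y_j,Y_{j+1},Y_{j+2},\sigma_j,\sigma_{j+1}$ satisfy the relations of $\BB_3$, and they commute with all other $Y_k$. So they define a representation of $\BB_3$ on the vectors fixed by those other $Y_k$. Proposition \ref{hexagon} for this representation is (Q). Now apply Theorem \ref{gap}.
\end{proof}

\begin{remark}
The constant $1-\cos(\pi/n)$ is attained by the permutation representation of $\Sym_n$ on $\CC^n$, with all $Y_k$ acting trivially. So no unitary representation of $\BB_n$ has a smaller gap than the symmetric group does.
\end{remark}

\section{Gate groups defined by tableaux}\label{tableaux}

Let $\VV$ be a complex Hilbert space with an orthonormal basis $(e_L)$, indexed by the standard tableaux of a finite list of skew shapes with $n$ boxes. Shapes may be repeated. Let $c_j(L)$ be the content of the box containing $j$, that is, its column minus its row, and let
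$$
r_j(L)=c_{j+1}(L)-c_j(L).
$$
We assume that $|r_j(L)|\leq2n$ for all $j$ and $L$. The number $r_j(L)$ is never zero. The tableau $s_jL$, obtained by exchanging $j$ and $j+1$, is standard precisely when $|r_j(L)|\geq2$.

Define Hermitian operators on $\VV$ as follows.
\begin{itemize}
\item $X_je_L=c_j(L)e_L$.
\item $R_je_L=r_j(L)e_L$ if $r_j(L)=\pm1$, and $R_je_L=0$ otherwise.
\item For $r\geq2$, the operators $\tau_x^{j,r},\tau_y^{j,r},\tau_z^{j,r}$ act as the Pauli matrices on each ordered pair $(e_L,e_{s_jL})$ with $r_j(L)=r$, and as zero on all other basis vectors.
\end{itemize}
Then
\begin{equation}\label{signal}
X_{j+1}-X_j=R_j+\sum_{r\geq2}r\,\tau_z^{j,r}.
\end{equation}
Let $T$ be the torus of all $\exp(\ii\sum_k\phi_kX_k)$ with real $\phi_k$. Let $\Omega_j$ be the product of the commuting copies of $\SU(2)$ generated by the operators $\ii\tau^{j,r}$, one for each $r\geq 2$ that occurs. The operators $X_j+X_{j+1}$ and $X_k$, $k\neq j,j+1$, commute with $\Omega_j$. Together with \eqref{signal}, this shows that $T$ normalizes $\Omega_j$. Hence
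$$
\Gamma_j=\U(1)\cdot T\cdot\exp(\ii\RR R_j)\cdot\Omega_j
$$
is a compact group, where $\U(1)$ denotes the scalars.

\begin{lemma}\label{dense}
There is a unitary representation $\rho$ of $\BB_n$ on $\VV$ such that $\U(1)\rho(G_j)$ is a dense subgroup of $\Gamma_j$ for each $j$.
\end{lemma}

\begin{proof}
Let $\theta=1/(2n)$ and $q=e^{\ii\theta}$. For $1\leq|r|\leq2n$ set
$$
A(r)=\frac{q-q^{-1}}{1-q^{-2r}}=q^r\frac{\sin\theta}{\sin r\theta},\qquad b(r)=\sqrt{1-\frac{\sin^2\theta}{\sin^2r\theta}}.
$$
Thus $b(\pm1)=0$, and $b(r)>0$ otherwise. Define
\begin{equation}\label{young}
\rho(Y_j)=q^{2X_j},\qquad\rho(\sigma_j)e_L=A(r)e_L+b(r)e_{s_jL},\quad\mbox{where }r=r_j(L).
\end{equation}
This is the orthogonal form of the skew shape representations of the affine Hecke algebra, compare \cite{Wen}. Indeed, by \cite[Theorem 4.1]{Ram}, the relations of $\BB_n$ hold if $b(r)$ is replaced by $m(r)=q^{-1}+A(r)$ and $e_{s_jL}$ is read as zero when $s_jL$ is not standard. We have $m(r)m(-r)=b(r)^2$. Multiply the basis vector of $L$ in that representation by $\prod m(r)/b(r)$, where the product is over the pairs of boxes whose contents differ by some $r\geq2$ and in which the box of larger content has the smaller entry. In the new basis the representation is \eqref{young}.

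The operator $\rho(\sigma_j)$ acts by $q$ where $r_j=1$, and by $-q^{-1}$ where $r_j=-1$. On a pair $(e_L,e_{s_jL})$ with $r_j(L)=r\geq2$ it acts by a unitary matrix of determinant $-1$ which depends only on $r$ and has no zero entry. Hence $\rho$ is unitary, and
\begin{equation}\label{sigma}
\rho(\sigma_j)\in\ii\exp\big(\ii(\theta-\pi/2)R_j\big)\cdot\Omega_j.
\end{equation}
In particular $\rho(G_j)\subseteq\Gamma_j$.

Let $\Gamma$ be the closure of $\U(1)\rho(G_j)$. Since $\theta/\pi$ is irrational, $\Gamma$ contains $T$. So its Lie algebra contains $D=\ii(X_{j+1}-X_j)$ and $D'=\rho(\sigma_j)D\rho(\sigma_j)^{-1}$. By \eqref{signal}, $D'$ is the sum of a diagonal operator and, for each $r$ that occurs, a nonzero element of the plane spanned by $\ii\tau_x^{j,r}$ and $\ii\tau_y^{j,r}$. The operator $(\operatorname{ad}D)^2$ kills diagonal operators and acts on this plane by $-4r^2$. Applying polynomials in $\operatorname{ad}D$ to $D'$, we find that the Lie algebra contains each of these planes. Therefore $\Omega_j\subseteq\Gamma$. Finally $\exp(\ii\RR R_j)\subseteq\Gamma$, by \eqref{sigma} and the irrationality of $\theta/\pi$.
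\end{proof}

\begin{corollary}\label{gates}
Let $\Phi$ be a continuous finite-dimensional unitary representation of $\U(\VV)$ which is trivial on scalars. Let $v$ be a unit vector orthogonal to all vectors fixed by $\Gamma_1,\ldots,\Gamma_{n-1}$. Then there are $j$ and $g\in\Gamma_j$ such that
$$
|\Phi(g)v-v|\geq n^{-3/2}.
$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{main-braid} to $\Phi\circ\rho$. By Lemma \ref{dense}, $P_j$ is the average of $\Phi$ over $\Gamma_j$, and $Pv=0$. Hence $|v-P_jv|\geq n^{-3/2}$ for some $j$. The vector $v-P_jv$ is the average of $v-\Phi(g)v$ over $g\in\Gamma_j$.
\end{proof}

\section{Symmetric random circuits}\label{circuits}

Let $\VV=(\CC^d)^{\otimes n}$, where $n,d\geq2$. For $1\leq j\leq n-1$, let $K_j$ be the group of symmetric unitaries acting on the sites $j$ and $j+1$. We consider two symmetries.
\begin{itemize}
\item \emph{Conserved charge.} Here $d=2$, the standard basis is indexed by $x\in\{0,1\}^n$, and $K_j\cong\U(1)\times\U(2)\times\U(1)$ consists of the two-site gates which preserve $x_j+x_{j+1}$.
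\item \emph{$\SU(d)$ symmetry.} Here $K_j$ consists of the two-site gates which commute with $u\otimes u$ for all $u\in\SU(d)$. These are the scalar multiples of $\exp(\ii\phi S_j)$, where $S_j$ swaps the two sites.
\end{itemize}
In both cases $K_j$ contains the scalars and the swap $S_j$. We call the elements of $K_j$ \emph{gates on the edge $j$}. A step of the random circuit chooses $j$ uniformly and applies a Haar random element of $K_j$. Let $\GG$ be the closure of the group generated by all $K_j$.

The $t$th moment is the representation $\Phi(g)=g^{\otimes t}\otimes\bar g^{\otimes t}$. Let $\Pi_j$ and $\Pi$ be its averages over $K_j$ and $\GG$. The \emph{spectral gap} $\gamma(n,t)$ is the largest $\gamma$ for which
$$
\sum_{j=1}^{n-1}(I-\Pi_j)\succeq\gamma\,(I-\Pi).
$$

Throughout this section we fix a unit vector $v$ with $\Pi v=0$, and write
$$
\delta(g)=|\Phi(g)v-v|,\qquad\EE=\sum_{j=1}^{n-1}|v-\Pi_jv|^2.
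$$
Our task is to bound $\EE$ from below. We shall use
\begin{equation}\label{disp}
\delta(gg')\leq\delta(g)+\delta(g'),\qquad\delta(g)\leq2|v-\Pi_jv|\quad\mbox{for }g\in K_j.
\end{equation}

\subsection{Circuits with a conserved charge}

Take the skew shapes with $n$ boxes which consist of two rows with no common column, the contents of the rows starting at $0$ and at $n$. One row may be empty. A string $x\in\{0,1\}^n$ corresponds to the standard tableau which has $j$ in the row starting at $nx_j$. This puts $\VV$ in the setting of Section \ref{tableaux}. With $h_j=x_1+\cdots+x_{j-1}$, we have
\begin{equation}\label{content}
X_j=(1-x_j)(j-1-h_j)+x_j(n+h_j).
\end{equation}
Hence $r_j=1$ if $x_j=x_{j+1}$, and $r_j=n+2h_j-j+1$ if $(x_j,x_{j+1})=(0,1)$. So $R_j$ is the indicator of $x_j=x_{j+1}$. An element of $\Omega_j$ applies to the states $01,10$ of the sites $j,j+1$ a matrix in $\SU(2)$ which is an arbitrary function of $h_j$.

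\begin{lemma}\label{exact}
Every element of $\Gamma_j$ is a product of gates in which each edge is used at most $60n^2$ times.
\end{lemma}

\begin{proof}
Suppose $\ell$ is a real affine function of $x_1,\ldots,x_{k-1}$. To apply $\exp(\ii x_k\ell)$, swap the $k$th qubit to the left end, apply a diagonal phase as it passes each of the others, and swap it back. This uses each edge at most twice. By \eqref{content}, an element of $T$ is a scalar times $n$ such operators, so it uses each edge at most $2n$ times. The scalars and $\exp(\ii\phi R_j)$ lie in $K_j$.

It remains to treat $\Omega_j$, which we do by iterating the spin echo trick. Let $\tau_x,\tau_y,\tau_z$ be the Pauli matrices on the states $01,10$ of the sites $j,j+1$, extended by zero on $00$ and $11$. Thus $\tau_z=x_{j+1}-x_j$. Fix $0\leq h<j$ and $\tau\in\{\tau_x,\tau_y\}$, and let
$$
z_k=\exp\big(\ii\pi2^{-k-1}(h_j-h)\tau_z\big).
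$$
By the first paragraph, $z_k^{\pm1}$ uses each edge at most four times. Define
$$
u_0(\phi)=e^{\ii\phi\tau}\in K_j,\qquad u_{k+1}(\phi)=u_k(\phi/2)\,z_k\,u_k(\phi/2)\,z_k^{-1}.
$$
We claim that $u_k(\phi)$ acts as $e^{\ii\phi\tau}$ where $2^k$ divides $h_j-h$, and as the identity elsewhere. Assume this for $k$. Where $2^k$ does not divide $h_j-h$, the factors $z_k$ and $z_k^{-1}$ cancel. Where $h_j-h=2^km$, we have $z_k\tau z_k^{-1}=(-1)^m\tau$. So the two rotations add if $m$ is even and cancel if $m$ is odd. This proves the claim.

If $n\leq2^k<2n$, then $u_k(\phi)$ acts only where $h_j=h$, and it uses each edge at most $9\cdot2^k\leq18n$ times. Every matrix in $\SU(2)$ is a product of three rotations about the $x$- and $y$-axes, and $h$ takes fewer than $n$ values. Hence an element of $\Omega_j$ uses each edge at most $54n^2$ times.
\end{proof}

\begin{theorem}\label{main-U1}
For charge-conserving circuits on $n\geq2$ qubits and every $t\geq1$,
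$$
\gamma(n,t)\geq\frac1{120^2\,n^8}.
$$
\end{theorem}

\begin{proof}
We first check that the group generated by $\Gamma_1,\ldots,\Gamma_{n-1}$ contains every $K_j$. It contains the uncontrolled $\SU(2)$ on the states $01,10$ of each edge, since this lies in $\Omega_j$. It contains $\exp(\ii\phi x_1)$, since $X_1=nx_1$. Conjugating by the uncontrolled rotations gives $\exp(\ii\phi x_k)$ for all $k$. Together with the scalars and $\exp(\ii\phi R_j)$, these elements generate $K_j$.

So every vector fixed by all $\Gamma_j$ is fixed by $\GG$, and is therefore orthogonal to $v$. Let $g$ be given by Corollary \ref{gates}. By Lemma \ref{exact} and \eqref{disp},
$$
n^{-3/2}\leq\delta(g)\leq120n^2\sum_{j=1}^{n-1}|v-\Pi_jv|\leq120n^{5/2}\sqrt{\EE}.\qedhere
$$
\end{proof}

\begin{remark}
The fixed spaces of the groups $K_j$ themselves do not form a Lorentzian chain. Let $n=3$ and $t=2$, and let $\VV_1,\VV_2$ be the sectors of charge one and two. In the subrepresentation $\mathfrak{sl}(\VV_1)\otimes\mathfrak{sl}(\VV_2)$, the fixed space of $K_j$ is spanned by two orthonormal vectors. One is a product of two diagonal matrices, and the other is proportional to $\sum_a\tau_a\otimes\tau_a$. With suitable signs, the inner products between the bases for $K_1$ and $K_2$ are
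$$
\begin{pmatrix}1/4&\sqrt3/4\\ \sqrt3/4&1/12\end{pmatrix},
$$
and this matrix has norm $(1+\sqrt7)/6>1/2$. Passing to $\Gamma_1$ and $\Gamma_2$ deletes the second column. The remaining column has norm exactly $1/2$.
\end{remark}

\subsection{Circuits with $\SU(d)$ symmetry}

Decompose $\VV$ into irreducible representations of $\Sym_n$, and choose Young's orthogonal basis in each. This again puts $\VV$ in the setting of Section \ref{tableaux}, now with $|r_j(L)|\leq n-1$. By \cite{OV}, $X_k$ is the sum of the transpositions $(l\,k)$ with $l<k$, and
\begin{equation}\label{swap}
S_j=R_j+\sum_{r\geq2}\left(\frac1r\,\tau_z^{j,r}+\sqrt{1-r^{-2}}\;\tau_x^{j,r}\right).
\end{equation}
In particular
\begin{equation}\label{partial}
\exp(\ii\phi S_j)\in\exp(\ii\phi R_j)\cdot\Omega_j,
\end{equation}
so that $K_j\subseteq\Gamma_j$.

We use Suzuki's product formulas in the following form \cite[Theorem 1]{BACS}. Let $\eta>0$, $a\geq1$ and $0<\zeta<1$, and let $A_1,\ldots,A_m$ be Hermitian matrices of norm at most $a$. Then $\exp(\ii\sum_kA_k)$ is within distance $\zeta$, in operator norm, of a product of at most
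\begin{equation}\label{suzuki}
C_\eta\,m(ma)^{1+\eta}\zeta^{-\eta}
\end{equation}
factors $\exp(\ii\phi A_k)$ with $\phi$ real. Here and below, $C_\eta$ and $c_\eta$ denote positive constants which depend only on $\eta$ and may change from line to line.

\begin{lemma}\label{approx}
Let $0<\eta\leq1$ and $0<\zeta<1$. Every element of $\Gamma_j$ is within distance $\zeta$ of a product of at most $C_\eta n^{7+6\eta}\zeta^{-3\eta}$ gates.
\end{lemma}

\begin{proof}
By \eqref{partial}, $\Gamma_j=K_j\cdot T\cdot\Omega_j$. So it suffices to approximate the elements of $T$ and of $\Omega_j$ within $O(\zeta)$.

The $X_k$ have integer spectrum. Hence an element of $T$ is $\exp(\ii A)$, where $A$ is a combination of fewer than $n^2$ transpositions with coefficients in $[-\pi,\pi]$. For a transposition $(l\,k)$, the operator $\exp(\ii\phi\,(l\,k))$ is a gate conjugated by swaps, so it is a product of at most $2n$ gates. By \eqref{suzuki}, we can approximate an element of $T$ within $\zeta$ using
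\begin{equation}\label{torus}
C_\eta n^{5+2\eta}\zeta^{-\eta}
\end{equation}
gates.

For $0\leq k<2n$, let $z_k=\exp(\ii\pi k(X_{j+1}-X_j)/(2n))\in T$ and $A_k=z_kS_jz_k^{-1}$. By \eqref{signal} and \eqref{swap},
$$
A_k=R_j+\sum_{r=2}^{n-1}\frac1r\,\tau_z^{j,r}+\sum_{r=2}^{n-1}\sqrt{1-r^{-2}}\left(\cos\frac{\pi rk}n\,\tau_x^{j,r}-\sin\frac{\pi rk}n\,\tau_y^{j,r}\right).
$$
Fourier inversion on $\ZZ/2n\ZZ$ gives
$$
\tau_x^{j,r}=\frac1{n\sqrt{1-r^{-2}}}\sum_{k=0}^{2n-1}\cos\frac{\pi rk}n\,A_k,
$$
and the same formula with $-\sin$ in place of $\cos$ gives $\tau_y^{j,r}$. By Euler angles, an element of $\Omega_j$ is a product of three operators of the form $\exp(\ii\sum_r\phi_r\tau_x^{j,r})$ or $\exp(\ii\sum_r\phi_r\tau_y^{j,r})$, with $|\phi_r|\leq\pi$. Each of these is $\exp(\ii\sum_k\lambda_kA_k)$ with $|\lambda_k|\leq4$. By \eqref{suzuki}, it is within $\zeta$ of a product of at most $N=C_\eta n^{2+\eta}\zeta^{-\eta}$ factors $z_k\exp(\ii\phi S_j)z_k^{-1}$. Approximate each $z_k^{\pm1}$ within $\zeta/N$, using \eqref{torus}. The total error is $O(\zeta)$, and the number of gates is at most
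$$
C_\eta n^{5+2\eta}N^{1+\eta}\zeta^{-\eta}\leq C_\eta n^{7+6\eta}\zeta^{-3\eta}.\qedhere
$$
\end{proof}

\begin{theorem}\label{main-SUd}
For every $\eta>0$ there is $c_\eta>0$ such that, for $\SU(d)$-symmetric circuits and all $n,d\geq2$ and $t\geq1$,
$$
\gamma(n,t)\geq c_\eta\,n^{-18}\,t^{-\eta}.
$$
\end{theorem}

\begin{proof}
Since $K_j\subseteq\Gamma_j$, Corollary \ref{gates} applies to $v$ and gives $g\in\Gamma_j$ with $\delta(g)\geq n^{-3/2}$. Let $0<\eta\leq1/22$ and $\zeta=n^{-3/2}/(4t)$. By Lemma \ref{approx}, $g$ is within $\zeta$ of a product $g'$ of at most $N=C_\eta n^{7+11\eta}t^{3\eta}$ gates. We have $\|\Phi(g)-\Phi(g')\|\leq2t\zeta$, so by \eqref{disp},
$$
n^{-3/2}\leq\delta(g')+2t\zeta\leq2N\sqrt{\EE}+\tfrac12n^{-3/2}.
$$
Hence $\EE\geq1/(16n^3N^2)\geq c_\eta n^{-18}t^{-6\eta}$, and $\eta$ may be taken arbitrarily small.
\end{proof}

\subsection{Convergence to designs}

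A probability measure on $\GG$ is an \emph{$\varepsilon$-approximate $t$-design} if its $t$-fold twirling channel is within $\varepsilon$, in diamond norm, of that of the Haar measure on $\GG$.

\begin{corollary}\label{design}
The random circuit is an $\varepsilon$-approximate $t$-design on $\GG$ after
$$
O\big(n^9(nt+\log(1/\varepsilon))\big)
$$
steps in the charge-conserving case, and after
$$
O_\eta\big(n^{19}t^\eta(nt\log d+\log(1/\varepsilon))\big)
$$
steps in the $\SU(d)$-symmetric case.
\end{corollary}

\begin{proof}
After $m$ steps the expectation of $\Phi$ is $\big(\frac1{n-1}\sum_j\Pi_j\big)^m$, which is within $e^{-m\gamma(n,t)/n}$ of $\Pi$ in operator norm. The diamond distance between the two channels is at most $d^{nt}$ times this number, see \cite{BHH}.
\end{proof}

\begin{remark}
The group $\GG$ is in general smaller than the group of all symmetric unitaries \cite{Mar}. For qubits, the Haar measures of the two groups nevertheless have the same moments up to $t$ of order $n$ for a conserved charge, and up to $t$ of order $n^2$ for $\SU(2)$, see \cite{HFCL,MSSY}. In those ranges Corollary \ref{design} gives designs for the full symmetric group. For $d\geq3$, two-site gates obey further conservation laws \cite{MLH}, and our statement concerns $\GG$.
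\end{remark}

\begin{remark}
The line may be replaced by any connected graph, at the cost of another polynomial factor in $n$. Indeed, a gate on any two sites is a product of at most $2n$ gates on the edges of the graph, and \eqref{disp} applies.
\end{remark}

\section{Hurwitz orbits}\label{hurwitz}

Let $G$ be a nontrivial finite group. The braid group acts on $G^n$ by the \emph{Hurwitz moves}
$$
\sigma_j(\ldots,g_j,g_{j+1},\ldots)=(\ldots,g_jg_{j+1}g_j^{-1},g_j,\ldots).
$$
An orbit may have exponentially many elements. The next theorem makes no assumption on the orbit, and it is polynomial in both $n$ and $|G|$.

\begin{theorem}\label{main-hurwitz}
Let $\mathcal O\subseteq G^n$ be a Hurwitz orbit, and let $f\in\ell^2(\mathcal O)$ have mean zero. Then
$$
\sum_{j=1}^{n-1}|\sigma_jf-f|^2\geq\frac{|f|^2}{2n^5|G|^6}.
$$
In particular, the lazy random walk by Hurwitz moves and their inverses mixes in $O(n^7|G|^6\log|G|)$ steps, and the diameter of $\mathcal O$ obeys the same bound.
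\end{theorem}

\begin{proof}
Let $\BB_n$ act with $Y_1$ trivial, and let $\EE$ denote the left side. Then $Y_k=\sigma_{k-1}\cdots\sigma_1\sigma_1\cdots\sigma_{k-1}$, so $|Y_kf-f|^2\leq4n\EE$.

The full twist $Y_1\cdots Y_k$ conjugates the first $k$ entries by their product. Hence $Y_k$ conjugates the first $k-1$ entries by a common element of $G$, and fixes the entries after the $k$th. It follows that all orbits of $\langle Y_k\rangle$ and of $F_j=\langle Y_j,\sigma_j\rangle$ have at most $|G|^3$ elements.

On a connected graph with at most $N$ vertices, the sum of the squared deviations of a function from its mean is at most $N^2/2$ times the sum of its squared differences along the edges. So the squared distance from $f$ to the fixed space of any of these groups is at most $\frac12|G|^6(4n+1)\EE\leq\frac52n|G|^6\EE$. The projection $P_j$ is a product of $n-1$ commuting projections onto such fixed spaces, whence $|f-P_jf|^2\leq\frac52n^2|G|^6\EE$. Theorem \ref{main-braid} now gives
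$$
2n^{-2}|f|^2\leq\tfrac52n^3|G|^6\EE.
$$
The lazy walk therefore has spectral gap at least $1/(8n^6|G|^6)$, and the last two claims follow since $\log|\mathcal O|\leq n\log|G|$.
\end{proof}

For a conserved charge, the operators $\sum_ja_jx_j$ show that $\gamma(n,t)\leq1-\cos(\pi/n)$. This is the lower bound which Theorem \ref{main-braid} gives for the groups $\Gamma_j$. All of the loss in Theorem \ref{main-U1} therefore comes from the comparison of $\Gamma_j$ with the local gates.

\begin{question}
Is $\gamma(n,t)\geq cn^{-2}$ for charge-conserving circuits, uniformly in $t$? Can the factor $t^{-\eta}$ be removed from Theorem \ref{main-SUd}?
\end{question}

\end{document}
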